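\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corr}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{{\normalfont(\roman{enumi})}}

\makeatletter
\renewcommand{\subsection}{\@startsection{subsection}{2}{0pt}%
{-3ex plus -1ex minus -0.2ex}{-2mm}{\normalfont\bfseries}}
\makeatother

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\calo}{\mathcal{O}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\Z}{\mathcal{Z}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
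\newcommand{\CC}{\mathcal{C}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\wh}{\widehat}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Spf}{\operatorname{Spf}}
\newcommand{\Sing}{\operatorname{Sing}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\KV}[1]{K_0(\mathrm{Var}_{#1})}

\title{Symplectic flops and\\ the Grothendieck ring of varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
By motivic integration, $K$-equivalent smooth varieties have the same
class in a localized and completed Grothendieck ring of varieties. It
is an open question whether their classes agree in the Grothendieck
ring itself. We answer this question affirmatively for symplectic
varieties. More precisely, two $\Q$-factorial terminal symplectic
varieties which are projective over a base $S$ and birational over $S$
have the same class in $\KV{S}$, and so do their singular loci. This
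applies to birational projective hyperk\"ahler manifolds of any
deformation type, to the fibers of symplectic resolutions, and to the
fibers of Lagrangian fibrations.
\end{abstract}

\tableofcontents

\section*{Introduction}

V. Batyrev proved in \cite{Ba} that birational Calabi--Yau manifolds
have the same Betti numbers. Motivic integration, introduced by
M. Kontsevich and developed by J. Denef and F. Loeser \cite{DL}, gives
the following refinement.
\begin{itemize}
\item Two $K$-equivalent smooth projective varieties, for instance two
birational ones with trivial canonical bundles, have the same class in
the completion of the ring $\KV{\C}[\LL^{-1}]$ with respect to
dimension.
\end{itemize}
Here $\KV{\C}$ is the Grothendieck ring of varieties and $\LL$ is the
class of the affine line. By weak factorization, one can replace the
completion with a suitable localization, see \cite[Section 7]{Kaw}.

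It is natural to ask whether the equality holds in $\KV{\C}$ itself;
see \cite{IS} for this circle of questions. The difference is real.
L. Borisov \cite{Bo} has shown that $\LL$ is a zero divisor, so that
the map to the completion is not injective. Moreover, both methods
divide by expressions in $\LL$ which depend on the discrepancies of a
common resolution, and they give no way to remove these denominators.

In this paper we prove the equality in the Grothendieck ring itself
for symplectic varieties (Theorem~\ref{main}). The varieties need not
be compact, they may be singular, and the equality holds relative to
any base. In the singular case motivic integration compares only the
stringy invariants, whereas we compare the actual classes.

Several other invariants are known to agree. Birational compact
hyperk\"ahler manifolds are deformation equivalent by a theorem of
D. Huybrechts \cite{H}, and U. Rie\ss{} \cite{R} deduced that in the
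projective case their Chow rings are isomorphic. Local deformation
results for symplectic resolutions and flops are due to D. Kaledin
\cite{K1} and Y. Namikawa \cite{N}.

Our proof has two ingredients. The first is the twistor deformation of
\cite{K1}, \cite{K2}, \cite{N}. It deforms both sides of a symplectic
flop so that the generic fibers become isomorphic. The second is a
specialization homomorphism of Grothendieck rings, of the kind
constructed by F. Bittner \cite{Bi2} and, without inverting $\LL$, by
J. Nicaise and E. Shinder \cite{NS}. For smooth projective
hyperk\"ahler manifolds, one should also be able to obtain our result
by adapting \cite{NS} to the families of algebraic spaces used in
\cite{R}. In general there are three difficulties: the twistor
deformation exists only locally on the base, it is not of finite type,
and its special fiber is singular. We deal with the first by working
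in the relative Grothendieck ring, with the second by Artin
approximation, and with the third by deforming a whole system of
resolutions along with the variety.

We do not settle the question for arbitrary $K$-equivalent varieties.
Nor do we prove that birational symplectic varieties are piecewise
isomorphic, which is a stronger property than equality of classes.

Section~\ref{stat} contains the precise statements and the plan of the
proof.

\section{Statements of the results.}\label{stat}

\subsection*{Notations.}
Varieties are irreducible and defined over $\C$. For a Noetherian
scheme $S$, the group $\KV{S}$ is generated by the isomorphism classes
of separated $S$-schemes of finite type, with the relations
$[Z]=[F]+[Z\setminus F]$ for closed subschemes $F\subset Z$. Any map
$S'\to S$ induces a base change homomorphism $\KV{S}\to\KV{S'}$. By
cutting $S$ into locally closed pieces, one sees that {\em equality in
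$\KV{S}$ can be checked on an open cover of $S$}. If $\Z$ is a scheme
with a function $t$, we write $\Z_\eta$ for the open subset $t\neq0$
and call it the generic fiber. The closed subscheme $t=0$ is the
special fiber.

\medskip

We use A. Beauville's definition \cite{Be}.

\begin{defn}
A {\em symplectic variety} is a normal variety $X$ with a closed
non-degenerate algebraic $2$-form $\Omega$ on its smooth locus which
extends to a regular form on one, hence on every, resolution of $X$.
\end{defn}

Such a variety has trivial canonical class and rational Gorenstein,
hence canonical, singularities \cite[Proposition 1.3]{Be}.

\begin{defn}\label{flop.def}
A {\em symplectic flop} is a pair of projective birational maps
$\pi:X\to Y$, $\pi':X'\to Y$ of symplectic varieties such that
\begin{enumerate}
\item both maps are isomorphisms in codimension $1$ and preserve the
symplectic forms, and
\item there are line bundles $L$ on $X$ and $L'$ on $X'$ which agree
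in codimension $1$, with $L$ ample over $Y$ and $L'$ anti-ample over
$Y$.
\end{enumerate}
\end{defn}

In Section~\ref{geom} we recall how birational maps decompose into
flops, and collect some facts on vector fields. Section~\ref{spec} is
independent of symplectic geometry; it shows that relations in the
Grothendieck ring specialize in formal families. In Section~\ref{tw}
we construct the twistor deformation by regluing, in a form which also
applies to subvarieties and their resolutions. These are combined in
Section~\ref{pf} to prove the main result.

\begin{theorem}\label{main}
Let $X$, $X'$ be $\Q$-factorial symplectic varieties, projective over
a variety $S$, and let $\phi:X\dashrightarrow X'$ be a birational map
over $S$. Assume either that $X$ and $X'$ are terminal (for example,
smooth), or that $\phi$ is an isomorphism in codimension $1$. Then
$$
[X]=[X']\qquad\text{and}\qquad[\Sing X]=[\Sing X']
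$$
in $\KV{S}$.
\end{theorem}

Taking $S$ to be a point, or a common contraction, we get the
following.

\begin{corr}\mbox{}
\begin{enumerate}
\item Birational projective hyperk\"ahler manifolds have the same
class in $\KV{\C}$.
\item Any two projective symplectic resolutions of a variety $Y$ have
the same class in $\KV{Y}$. The same holds for any two projective
$\Q$-factorial terminalizations of a symplectic variety $Y$. In
particular, their fibers over any point of $Y$ have the same class.
\end{enumerate}
\end{corr}

In Section~\ref{app} we apply the theorem to Lagrangian fibrations. We
show that the class of the space of stable sheaves supported on a
given curve in a K3 surface does not depend on the generic
polarization, even when the curve is reducible or non-reduced
(Proposition~\ref{bm}).

\section{Geometry.}\label{geom}

\subsection{Flops.}
The following is a standard consequence of the Minimal Model Program.

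\begin{lemma}\label{mmp}
In the setting of Theorem~\ref{main}, assume that $S$ is affine. Then
$\phi$ is a composition of symplectic flops over $S$, the symplectic
forms being those induced from $X$.
\end{lemma}

\begin{proof}
We may embed $S$ in an affine space and use that space as the base.
Assume first that $X$ and $X'$ are terminal. On a common resolution,
the canonical class is represented by effective divisors $E$, $E'$
whose components are exactly the divisors exceptional over $X$,
respectively over $X'$. The negativity lemma \cite[Lemma 3.39]{KM},
applied on both sides, gives $E=E'$. Thus in both cases $\phi$ is an
isomorphism in codimension $1$.

Let $H$ be the strict transform of a general very ample divisor on
$X'$. It is big over $S$, its linear system has no fixed components,
and $(X,\epsilon H)$ is klt for small $\epsilon>0$. By
\cite[Corollary 1.4.2]{BCHM}, a $(K_X+\epsilon H)$-program with
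scaling over $S$ terminates. At each step the contracted curves lie in
the base locus of the transform of $|H|$. Hence each step is a flip
$X_i\to Y_i\leftarrow X_{i+1}$. On the last model $X_r$ the transform
of $H$ is semiample and defines a small projective birational morphism
$X_r\to X'$. This is an isomorphism because $X'$ is $\Q$-factorial.

The form on $X_i$ induces non-degenerate forms on the smooth loci of
$Y_i$ and $X_{i+1}$, and these extend to a common resolution. So $Y_i$
and $X_{i+1}$ are symplectic. A sufficiently divisible multiple of
$-H$ gives the line bundles of Definition~\ref{flop.def}.
\end{proof}

\begin{lemma}\label{vanish}
Let $X\to Y\leftarrow X'$ be a symplectic flop with $Y$ affine. Let
$U\subset Y$ be the open set over which both maps are isomorphisms.
Then $H^i(X,\calo_X)=H^i(X',\calo_{X'})=0$ for $i>0$, and
$H^1(U,\calo_U)=0$.
\end{lemma}

\begin{proof}
The first claim holds because all three varieties have rational
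singularities. The exceptional loci have codimension $\geq2$ and are
covered by contracted curves. Therefore $Y\setminus U$ has codimension
$\geq3$. Since $Y$ is affine and Cohen--Macaulay, we get
$H^1(U,\calo_U)=H^2_{Y\setminus U}(Y,\calo_Y)=0$.
\end{proof}

\subsection{Vector fields.}\label{vf}
We need two facts on derivations of schemes of finite type over $\C$.
\begin{itemize}
\item A derivation which preserves an ideal also preserves its radical
and its minimal primes. A derivation of a reduced scheme preserves the
ideal of the singular locus and lifts to the normalization
(A. Seidenberg, \cite{S1}, \cite{S2}).
\item Every local vector field on a normal variety lifts to its
functorial resolution \cite[Corollary 4.7]{GKK}. This resolution is a
composition of blow-ups with centers over the singular locus.
\end{itemize}
By {\em the resolution} of a reduced scheme we will mean the
functorial resolution of its normalization.

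Let $X$ be a symplectic variety. For a local function $f$, define the
vector field $H_f$ by $\iota_{H_f}\Omega=df$, and put
$\{f,g\}=H_f(g)$. By normality this is a Poisson bracket on the whole
of $X$. We write it as $\{f,g\}=\Theta(df,dg)$, where $\Theta$ is a
skew form on the sheaf $\Omega^1_X$ of K\"ahler differentials.

\begin{defn}
A {\em Hamiltonian $X$-scheme} is a projective morphism $q:Z\to X$
together with an $\calo_X$-linear map
$\Omega^1_X\to q_*\mathcal{D}er(\calo_Z)$, $\xi\mapsto H_\xi$, such
that
\begin{equation}\label{ham}
H_{df}(q^*g)=q^*\{f,g\},\qquad[H_{df},H_{dg}]=H_{d\{f,g\}}.
\end{equation}
Morphisms of Hamiltonian $X$-schemes are the $X$-morphisms compatible
with all the $H_\xi$.
\end{defn}

The variety $X$ itself is Hamiltonian. A closed subscheme of a
Hamiltonian scheme is Hamiltonian if its ideal is preserved by the
$H_\xi$. By the facts above, if $Z$ is Hamiltonian, then so are
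$Z_{red}$, its irreducible components, its reduced singular locus and
its resolution. In the last case the lifts of the vector fields are
unique, so that linearity and \eqref{ham} are automatic.

\section{Specialization.}\label{spec}

\subsection{Families of finite type.}
The next lemma is a relative form of the specialization map of
\cite{NS}; compare also \cite{Bi2}. We give the proof, since it is
essential for us that nothing is inverted.

\begin{lemma}\label{psi}
Let $B$ be a variety with a function $t$ and special fiber $B_o$.
There is a homomorphism $\Psi:\KV{B_\eta}\to\KV{B_o}$ with the
following property. If $V$ is smooth over $\C$ and proper over $B$,
and its special fiber $V_o$ is a smooth divisor, then
$\Psi[V_\eta]=[V_o]$.
\end{lemma}

\begin{proof}
By \cite[Theorem 5.1]{Bi1}, the group $\KV{B_\eta}$ is generated by
the varieties which are smooth over $\C$ and proper over $B_\eta$,
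subject to the blow-up relations. Any such variety is the generic
fiber of a smooth variety $V$, proper over $B$, whose reduced special
fiber $D$ is a divisor with simple normal crossings. Let $D^{(r)}$ be
the set of points which lie on exactly $r$ components of $D$, and put
\begin{equation}\label{psi.eq}
\Psi[V_\eta]=\sum_{r\geq1}(1-\LL)^{r-1}[D^{(r)}].
\end{equation}

We check that this does not depend on $V$. By weak factorization
\cite[Theorem 0.3.1]{AKMW}, it is enough to consider the blow-up of a
smooth irreducible center $F\subset D$ which has normal crossings with
$D$. Let $c$ be the codimension of $F$ in $V$, and let $m\geq1$ be the
number of components of $D$ containing $F$. Over $F\cap D^{(r)}$, the
exceptional divisor is a Zariski locally trivial bundle with fiber
$\PP^{c-1}$, and the strict transforms of these $m$ components cut out
coordinate hyperplanes. Let $P_i\in\mathbb{Z}[\LL]$ be the class of
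the set of points of $\PP^{c-1}$ lying on exactly $i$ of them. Such a
point lies on $1+r-m+i$ components of the new divisor. Passing to the
cone $\Aff^c\setminus0$, we obtain the identity of polynomials
$$
(\LL-1)\sum_i(1-\LL)^iP_i
=\LL^{c-m}\bigl((\LL-1)+(1-\LL)\bigr)^m-(1-\LL)^m.
$$
Hence $\sum_i(1-\LL)^iP_i=(1-\LL)^{m-1}$ in the polynomial ring
$\mathbb{Z}[\LL]$. The total weight of the fiber is therefore
$(1-\LL)^{r-1}$, and \eqref{psi.eq} is unchanged.

Finally, given a smooth center in $V_\eta$, choose $V$ so that the
closure $F$ of the center is smooth and transversal to all the strata
of $D$. Then $F$, the blow-up of $V$ along $F$, and the exceptional
divisor can all be used in \eqref{psi.eq}. The blow-up relation holds
separately over each $D^{(r)}$, so $\Psi$ respects it.
\end{proof}

\subsection{Formal families.}
Put $\Lambda=\C[x_1,\dots,x_N][[t]]$, so that the special fiber of
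$\Spec\Lambda$ is $\Aff^N$. We will use the approximation theorem of
M. Artin and D. Popescu for henselian pairs \cite[Tag 0AH5]{St}, in
the following form.
\begin{itemize}
\item Let $R\subset\Lambda$ be a finitely generated
$\C[x,t]$-subalgebra. Then there exist an \'etale $\C[x,t]$-algebra
$B$ with $B/tB=\C[x]$ and a $\C[x,t]$-algebra map $R\to B$ which
agrees with the inclusion $R\subset\Lambda$ modulo $t$.
\end{itemize}

\begin{prop}\label{formal}
Let $\W_1,\dots,\W_r$ be projective $\Lambda$-schemes without
$t$-torsion whose special fibers $W_j$ are smooth over $\C$. If
$$
\sum n_j[\W_{j,\eta}]=0\quad\text{in }\KV{\Lambda[1/t]},
$$
then $\sum n_j[W_j]=0$ in $\KV{\Aff^N}$.
\end{prop}

\begin{proof}
Embed each $\W_j$ in a projective space $P$ over $\Lambda$ and choose
an exact sequence
\begin{equation}\label{pres}
F_2\longrightarrow F_1\longrightarrow\calo_P\longrightarrow
\calo_{\W_j}\longrightarrow0,
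\end{equation}
where $F_1$, $F_2$ are sums of line bundles $\calo_P(-d)$. Since
$\W_j$ has no $t$-torsion, the sequence stays exact modulo $t$.

Choose a finitely generated $\C[x,t]$-subalgebra $R\subset\Lambda$
over which all the complexes $F_2\to F_1\to\calo_P$ are defined. They
define models of the $\W_j$ over $R$. The given relation involves only
finitely many schemes, closed embeddings and isomorphisms. Therefore,
after enlarging $R$, it holds for these models in $\KV{R[1/t]}$
(\cite[IV, \S8]{EGA}). Choose $R\to B$ as above and pull back. We
obtain projective $B$-schemes $V_j$ with the same special fibers
$W_j$, and with
$$
\sum n_j[V_{j,\eta}]=0\quad\text{in }\KV{B[1/t]}.
$$

The complex $F_2\to F_1\to\calo$ defining $V_j$ has the same reduction
modulo $t$ as \eqref{pres}, and this reduction is exact at $F_1$. Thus
every relation between the equations of $W_j$ lifts to a relation
between the equations of $V_j$. This means that $t$ is not a zero
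divisor on $V_j$. So $W_j$ is a smooth Cartier divisor in $V_j$, and
$V_j$ is smooth near it. The images of the non-smooth loci of the
$V_j$ in $\Spec B$ are closed and do not meet the special fiber. We
remove them, together with the components of $\Spec B$ which do not
meet the special fiber, and apply Lemma~\ref{psi}.
\end{proof}

\section{Twistor deformations.}\label{tw}

In this section $X\to Y$ is either side of a symplectic flop with $Y$
affine, and $L$ is the corresponding line bundle on $X$. Thus $L$ is
ample or anti-ample.

Twistor deformations were constructed in \cite{K1} for symplectic
resolutions and in \cite{K2} for Poisson schemes. Their local
triviality for terminal symplectic varieties is proved in \cite{N}. We
need to deform all Hamiltonian $X$-schemes at once, so we give a
construction by explicit regluing.

\subsection{The construction.}\label{constr}
Let $\Omega^1_{\log}\subset\Omega^1_X$ be the sheaf of $\C$-vector
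spaces generated by the forms $d\log g$, $g\in\calo_X^*$. Put
$$
\g=t\,\Omega^1_{\log}\oplus t^2\calo_X[[t]].
$$
For $a=t\xi+f$ in $\g$, write $da=t\xi+df$, where $d$ is
$\C[[t]]$-linear. The formula
$$
\{a,b\}=\Theta(da,db)\in t^2\calo_X[[t]]
$$
makes $\g$ a sheaf of Lie algebras. Indeed, the Jacobi identity can be
checked analytically on the smooth locus, where $\xi$ is locally
exact. A bracket of $m$ elements is divisible by $t^m$. Hence the
Campbell--Hausdorff formula turns $\g$ into a sheaf of groups $\G$.

The group $\G$ is complete with respect to the normal subgroups
$\G^m=t^m\calo_X[[t]]$, $m\geq2$. We have $\G/\G^2=\Omega^1_{\log}$,
and $\G^m/\G^{m+1}=\calo_X$ is central in $\G/\G^{m+1}$.

Choose a finite affine cover $\{V_i\}$ of $X$ which trivializes $L$,
with transition functions $g_{ij}$.

\begin{lemma}\label{cocycle}
The cocycle $t\,d\log g_{ij}$ lifts to a cocycle
$a_{ij}\in\G(V_i\cap V_j)$. On an open set $U$ with
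$H^1(U,\calo_U)=0$, any two $\G$-cocycles which lift the class
$t\,d\log[L|_U]$ are cohomologous.
\end{lemma}

\begin{proof}
The obstruction to lifting a cocycle from $\G/\G^m$ to $\G/\G^{m+1}$
lies in $H^2(X,\calo_X)$, which vanishes by Lemma~\ref{vanish}. For
the second claim, pass to a common affine cover of $U$ on which, after
changing one cocycle by a coboundary, the two agree modulo $\G^2$. If
they agree modulo $\G^m$, their difference modulo $\G^{m+1}$ is a
$1$-cocycle in $\calo_U$. It can be removed by a $0$-cochain with
values in $\G^m$. The product of these cochains converges.
\end{proof}

Fix the cocycle $a_{ij}$, and let $q:Z\to X$ be a Hamiltonian
$X$-scheme. A section $a$ of $\g$ over $V$ acts on $\calo_Z[[t]]$ over
$q^{-1}(V)$ by the derivation $H_a=H_{da}$, which is divisible by $t$.
By \eqref{ham} and the Leibniz rule, we have $[H_a,H_b]=H_{\{a,b\}}$.
Therefore $a\mapsto\exp H_a$ is an action of $\G$. We glue the formal
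schemes $q^{-1}(V_i)\times\Spf\C[[t]]$ by the automorphisms
$\exp H_{a_{ij}}$, and denote the result by $\wh{Z}$. This is a
Zariski locally trivial formal deformation of $Z$, and it is
functorial in $Z$.

\subsection{Algebraization.}
Put $A=H^0(\wh{X},\calo)$ and $\Y=\Spec A$. The algebra $A$ is
$t$-adically complete. Since $H^1(X,\calo_X)=0$, we have
$A/tA=\calo(Y)$. Lifting generators of $\calo(Y)$ gives a surjection
$\Lambda\to A$, where $\Lambda$ is as in Section~\ref{spec}. The ring
$\Lambda$ is excellent \cite{V}, hence so is $A$. Every $\wh{Z}$ is a
proper formal scheme over $\Spf A$.

Say that a Hamiltonian $X$-scheme $Z$ is {\em polarized} if some ample
line bundle on $Z$ extends to $\wh{Z}$. In this case $\wh{Z}$ is the
completion of a projective $A$-scheme $\Z$, and morphisms algebraize
uniquely (\cite[III, 5.4.1 and 5.4.5]{EGA}). We call $\Z$ the {\em
twist} of $Z$, and denote twists by calligraphic letters. Since $t$
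lies in the Jacobson radical of $A$, all the closed points of $\Z$ lie
in its special fiber $Z$. The scheme $\Z$ has no $t$-torsion.

Since $H^2(X,\calo_X)=0$, the bundle $L$ extends to $\wh{X}$. Thus $X$
is polarized. Its twist $\X$ carries a line bundle $\mathcal{L}$
extending $L$, which is ample or anti-ample. By the theorem on formal
functions, $H^0(\X,\calo_{\X})=A$.

The following lemma expresses local triviality in a way that also sees
the generic fiber.

\begin{lemma}\label{local}
Let $Z$ be polarized. There exist an affine scheme $T$ and regular
morphisms $T\to\Z$, $T\to Z$, the first of them faithfully flat, such
that
$$
\Z_1\times_{\Z}T\cong Z_1\times_ZT
$$
over $T$, functorially in the polarized Hamiltonian scheme $Z_1\to Z$.
\end{lemma}

\begin{proof}
Cover $Z\subset\Z$ by finitely many affine open subsets of $\Z$ whose
special fibers $\Spec D$ each lie over some $V_i$. The $t$-adic
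completion of the coordinate ring of such a subset is $D[[t]]$. Let
$T$ be the disjoint union of the schemes $\Spec D[[t]]$. Both
morphisms are regular, since completion maps of excellent rings are
regular. The image of $T\to\Z$ contains all the closed points and is
stable under generization, so this map is surjective. Finally, the two
fiber products are proper over $T$ and have the same $t$-adic
completion by construction. They are isomorphic by
\cite[III, 5.4.1]{EGA}.
\end{proof}

By flat descent, twisting preserves closed embeddings and surjections.
Since regular morphisms preserve and reflect regularity, we also see
that {\em the twist of $\Sing X$ is supported exactly on the
non-regular locus of $\X$}.

\subsection{The generic fiber.}
For smooth $X$ the next statement is \cite[Proposition 4.6]{K1}, and
the terminal case is treated in \cite{N}. We carry out the argument of
\cite{K1} on the twist of a resolution, where the $2$-form is allowed
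to degenerate.

\begin{prop}\label{generic}
The map $\X_\eta\to\Y_\eta$ is an isomorphism.
\end{prop}

\begin{proof}
Let $W\to X$ be the resolution. We will see in Lemma~\ref{pol}, whose
proof does not use this proposition, that $W$ is polarized. The form
$\Omega$ is regular and closed on $W$, and the identity
$\iota_{H_\xi}\Omega=\xi$ holds on $W$ by continuity.

\smallskip\noindent
{\em Step 1: the form in different charts.} On each chart of $\wh{W}$
we regard $\Omega$ as a continuous $2$-form over $\C$, and denote it
by $\Omega_i$. Let $a=t\xi+f$ be a section of $\g$. Cartan's formula
on the total space of the chart gives
$$
\mathrm{Lie}_{H_a}\Omega=dt\wedge\frac{\partial}{\partial t}(da)
=dt\wedge(\xi+O(t)).
$$
The operator $\mathrm{Lie}_{H_a}$ sends a form $dt\wedge\beta$ to a
form of the same kind and raises its order in $t$. Hence
$\exp(\mathrm{Lie}_{H_a})\Omega=\Omega+dt\wedge(\xi+O(t))$. Choose
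transition functions $G_{ij}$ for $\mathcal{L}$ on $\wh{X}$ which
reduce to $g_{ij}$ modulo $t$. On the overlaps of the charts we get
\begin{equation}\label{jump}
\Omega_j-\Omega_i=dt\wedge(d\log G_{ij}+t\gamma_{ij})
\end{equation}
for some regular $1$-forms $\gamma_{ij}$.

\smallskip\noindent
{\em Step 2: there are no contracted curves.} Assume that
$\X_\eta\to\Y_\eta$ has a fiber of positive dimension. Then it has one
over a closed point $y\in\Y_\eta$. The ring $A[1/t]$ is a quotient of
the Tate algebra $\Lambda[1/t]$. So the residue field of $y$ is finite
over $\C((t))$, and $A$ maps into its valuation ring. Since $\W\to\X$
is surjective, the fiber of $\W$ over $y$ contains a curve on which
$\mathcal{L}$ has non-zero degree. By semistable reduction for maps,
we obtain a finite extension $R=\C[[s]]$ of $\C[[t]]$, a regular
semistable projective curve $\CC$ over $R$, and a $\C[[t]]$-morphism
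$h:\CC\to\W$ such that $h^*\mathcal{L}$ has degree $e\neq0$ on the
generic fiber.

Let $\omega$ be the relative dualizing sheaf of $\CC/R$. On the
completion $\wh{\CC}$, the product with $ds$ identifies $\omega$ with
the sheaf of continuous $2$-forms over $\C$. (At a node $uv=s$, it
sends $dv/v$ to $du\wedge dv$.) Pulling back \eqref{jump}, we see that
the cochain
$$
\frac{dt}{ds}\bigl(d\log h^*G_{ij}+t\,h^*\gamma_{ij}\bigr)
$$
with values in $\omega$ is a coboundary. Since $\omega$ is
torsion-free, $h^*\gamma_{ij}$ is a cocycle; let $\gamma$ be its
class. Now apply the trace map
$$
\Tr:H^1(\wh{\CC},\omega)=H^1(\CC,\omega)\longrightarrow R.
$$
The cocycle $d\log h^*G_{ij}$ represents the Chern class of
$h^*\mathcal{L}$ up to sign, so its trace is $\pm e$. We obtain
$$
\frac{dt}{ds}\bigl(\pm e+t\Tr\gamma\bigr)=0.
$$
But $dt/ds\neq0$, and the second factor is a unit of $R$. This is a
contradiction.

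\smallskip

Thus the projective map $\X_\eta\to\Y_\eta$ is finite. It is an
isomorphism because $H^0(\X_\eta,\calo)=A[1/t]$.
\end{proof}

\section{The main theorem.}\label{pf}

\subsection{Reduction to smooth pieces.}
We keep the setting of Section~\ref{tw}. A Hamiltonian closed
subscheme of a polarized scheme is clearly polarized. The same is true
for resolutions.

\begin{lemma}\label{pol}
If $Z$ is reduced and polarized, then its resolution $\rho:W\to Z$ is
polarized.
\end{lemma}

\begin{proof}
The map $\rho$ is a composition of a finite map and of blow-ups with
centers over $\Sing Z$. Hence there is a $\rho$-ample divisor $D$
supported in $E=\rho^{-1}(\Sing Z)$. The ideal of $E$ is preserved by
the $H_\xi$, and the components of $D$ are irreducible components of
$E$. By Subsection~\ref{vf}, their ideals are preserved as well. These
ideals therefore glue to invertible sheaves on $\wh{W}$, so that
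$\calo(D)$ extends to $\wh{W}$. If $M$ is an ample bundle on $Z$ which
extends to $\wh{Z}$, then $\calo(D)\otimes\rho^*M^{\otimes m}$ extends
to $\wh{W}$ and is ample for large $m$.
\end{proof}

\begin{lemma}\label{pieces}
For every polarized $Z$ there exist smooth polarized Hamiltonian
$X$-schemes $W_j$ and integers $n_j$ such that
$$
[\Z]=\sum n_j[\W_j]\quad\text{in }\KV{\Y}.
$$
\end{lemma}

\begin{proof}
We use induction on $\dim Z$, the empty scheme being trivial. The
twist of $Z_{red}\to Z$ is a surjective closed embedding, so we may
assume that $Z$ is reduced. Let $\rho:W\to Z$ be the resolution, let
$F\subset Z$ be the reduced singular locus, and let $E=W\times_ZF$.
All these schemes are polarized. By Lemma~\ref{local} and flat
descent, $\E\subset\W$ is the preimage of $\F\subset\Z$, and the map
$\W\setminus\E\to\Z\setminus\F$ is an isomorphism. Hence
$$
[\Z]=[\W]-[\E]+[\F].
$$
The scheme $W$ is smooth, while $E$ and $F$ have smaller dimension
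than $Z$.
\end{proof}

\subsection{The two sides of a flop.}
We can now treat a single flop. No assumption of terminality or
$\Q$-factoriality is needed here.

\begin{prop}\label{flop}
For every symplectic flop $X\to Y\leftarrow X'$ we have $[X]=[X']$ and
$[\Sing X]=[\Sing X']$ in $\KV{Y}$.
\end{prop}

\begin{proof}
The claim is local on $Y$, so assume that $Y$ is affine. Apply
Section~\ref{tw} to the pairs $\langle X,L\rangle$ and
$\langle X',L'\rangle$. Let $U$ be the open set of Lemma~\ref{vanish}.
It is also an open subset of $X$ and of $X'$, with complements of
codimension $\geq2$. On $U$ the two Poisson brackets agree, and so do
the bundles $L$ and $L'$. By Lemmas~\ref{vanish} and~\ref{cocycle},
the two gluing cocycles are cohomologous on $U$. Hence $\wh{X}$ and
$\wh{X'}$ restrict to isomorphic deformations of $U$.

The structure sheaves of these formal schemes are locally
$\calo[[t]]$, and $X$, $X'$ are normal. Therefore restriction to $U$
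does not change their global sections. We obtain an isomorphism of
$\C[[t]]$-algebras
$$
A=H^0(\wh{X},\calo)\cong H^0(\wh{X'},\calo)
$$
which reduces to the identity of $\calo(Y)$. Thus $\X$ and $\X'$ are
projective over the same scheme $\Y=\Spec A$, and
Proposition~\ref{generic} gives
\begin{equation}\label{iso}
\X_\eta\cong\Y_\eta\cong\X'_\eta.
\end{equation}

Let $(Z,Z')$ be either $(X,X')$ or $(\Sing X,\Sing X')$. In both cases
$[\Z_\eta]=[\Z'_\eta]$ in $\KV{\Y_\eta}$. In the first case this is
\eqref{iso}. In the second case both sides are the class of the
non-regular locus of $\Y_\eta$, by the remark after Lemma~\ref{local}.

Use Lemma~\ref{pieces} to write $[\Z]=\sum n_j[\W_j]$ and
$[\Z']=\sum n'_k[\W'_k]$. Choose a surjection $\Lambda\to A$. The
schemes $\W_j$, $\W'_k$ are projective over $\Lambda$, have no
$t$-torsion, and have smooth special fibers. Restricting to the
generic fiber, we get
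$$
\sum n_j[\W_{j,\eta}]=\sum n'_k[\W'_{k,\eta}].
$$
Restricting to the special fiber and applying
Proposition~\ref{formal}, we conclude that
$$
[Z]=\sum n_j[W_j]=\sum n'_k[W'_k]=[Z']
$$
in $\KV{\Aff^N}$. It remains to restrict this to the closed subvariety
$Y\subset\Aff^N$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
The claim is local on $S$, and the assumptions pass to open subsets of
$S$. So we may assume that $S$ is affine. By Lemma~\ref{mmp}, the map
$\phi$ is a composition of symplectic flops
$X_i\to Y_i\leftarrow X_{i+1}$ over $S$. Apply Proposition~\ref{flop}
to each of them, and push the equalities forward along $Y_i\to S$.
\end{proof}

\section{An application -- sheaves on curves in a K3 surface.}\label{app}

Since Theorem~\ref{main} is relative, it gives information on
individual fibers, however singular they are. Here is an example.

Let $\Sigma$ be a projective K3 surface, and let $\beta$ be the class
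of an integral curve on $\Sigma$. Fix an integer $\chi\neq0$ such that
the Mukai vector $v=(0,\beta,\chi)$ is primitive. For a $v$-generic
polarization $H$, the moduli space $M_H(v)$ of $H$-stable sheaves is a
smooth projective symplectic variety (see \cite{M} for the symplectic
structure and \cite[Section 4]{KLS} for irreducibility). The Fitting
support defines a morphism $M_H(v)\to|\beta|$. For a curve
$C\in|\beta|$, denote the fiber over $C$ by $M_H(C,\chi)$.

If $C$ is integral, this fiber is the compactified Jacobian of $C$ and
does not depend on $H$. If $C$ is reducible, the set of stable sheaves
can change with $H$.

\begin{prop}\label{bm}
For every curve $C\in|\beta|$ and any two $v$-generic polarizations
$H$, $H'$, we have
$$
[M_H(C,\chi)]=[M_{H'}(C,\chi)]\quad\text{in }\KV{\C}.
$$
\end{prop}

\begin{proof}
A pure sheaf whose Fitting support is an integral curve is stable with
respect to every polarization. Such sheaves form a non-empty open
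subset common to $M_H(v)$ and $M_{H'}(v)$. Thus the two moduli spaces
are birational over $|\beta|$. By Theorem~\ref{main} they have the
same class in $\KV{|\beta|}$. Restricting to the point $C\in|\beta|$
gives the claim.
\end{proof}

\begin{thebibliography}{AKMW}

\bibitem[AKMW]{AKMW} D. Abramovich, K. Karu, K. Matsuki, and
J. W\l odarczyk, {\em Torification and factorization of birational
maps}, J. Amer. Math. Soc. {\bf 15} (2002).

\bibitem[Ba]{Ba} V. Batyrev, {\em Birational Calabi--Yau $n$-folds
have equal Betti numbers}, in: New trends in algebraic geometry,
Cambridge Univ. Press, 1999.

\bibitem[Be]{Be} A. Beauville, {\em Symplectic singularities},
Invent. Math. {\bf 139} (2000).

\bibitem[BCHM]{BCHM} C. Birkar, P. Cascini, C. Hacon, and
J. McKernan, {\em Existence of minimal models for varieties of log
general type}, J. Amer. Math. Soc. {\bf 23} (2010).

\bibitem[Bi1]{Bi1} F. Bittner, {\em The universal Euler characteristic
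for varieties of characteristic zero}, Compos. Math. {\bf 140} (2004).

\bibitem[Bi2]{Bi2} F. Bittner, {\em On motivic zeta functions and the
motivic nearby fiber}, Math. Z. {\bf 249} (2005).

\bibitem[Bo]{Bo} L. Borisov, {\em The class of the affine line is a
zero divisor in the Grothendieck ring}, J. Algebraic Geom. {\bf 27}
(2018).

\bibitem[DL]{DL} J. Denef and F. Loeser, {\em Germs of arcs on
singular algebraic varieties and motivic integration}, Invent. Math.
{\bf 135} (1999).

\bibitem[EGA]{EGA} A. Grothendieck and J. Dieudonn\'e, {\em
\'El\'ements de g\'eom\'etrie alg\'ebrique, III, IV}, Publ. Math.
IH\'ES (1961--1967).

\bibitem[GKK]{GKK} D. Greb, S. Kebekus, and S. Kov\'acs, {\em
Extension theorems for differential forms and Bogomolov--Sommese
vanishing on log canonical varieties}, Compos. Math. {\bf 146} (2010).

\bibitem[H]{H} D. Huybrechts, {\em Compact hyperk\"ahler manifolds:
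basic results}, Invent. Math. {\bf 135} (1999); erratum, {\bf 152}
(2003).

\bibitem[IS]{IS} F. Ivorra and J. Sebag, {\em G\'eom\'etrie
alg\'ebrique par morceaux, $K$-\'equivalence et motifs}, Enseign.
Math. {\bf 58} (2012).

\bibitem[K1]{K1} D. Kaledin, {\em Symplectic resolutions: deformations
and birational maps}, arXiv preprint, December 2000.

\bibitem[K2]{K2} D. Kaledin, {\em On the coordinate ring of a
projective Poisson scheme}, Math. Res. Lett. {\bf 13} (2006).

\bibitem[KLS]{KLS} D. Kaledin, M. Lehn, and Ch. Sorger, {\em Singular
symplectic moduli spaces}, Invent. Math. {\bf 164} (2006).

\bibitem[Kaw]{Kaw} Y. Kawamata, {\em Birational geometry and derived
categories}, arXiv:1710.07370.

\bibitem[KM]{KM} J. Koll\'ar and S. Mori, {\em Birational geometry of
algebraic varieties}, Cambridge Univ. Press, 1998.

\bibitem[M]{M} S. Mukai, {\em Symplectic structure of the moduli space
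of sheaves on an abelian or K3 surface}, Invent. Math. {\bf 77}
(1984).

\bibitem[N]{N} Y. Namikawa, {\em Flops and Poisson deformations of
symplectic varieties}, Publ. RIMS {\bf 44} (2008).

\bibitem[NS]{NS} J. Nicaise and E. Shinder, {\em The motivic nearby
fiber and degeneration of stable rationality}, Invent. Math. {\bf 217}
(2019).

\bibitem[R]{R} U. Rie\ss, {\em On the Chow ring of birational
irreducible symplectic varieties}, Manuscripta Math. {\bf 145} (2014).

\bibitem[S1]{S1} A. Seidenberg, {\em Derivations and integral
closure}, Pacific J. Math. {\bf 16} (1966).

\bibitem[S2]{S2} A. Seidenberg, {\em Differential ideals in rings of
finitely generated type}, Amer. J. Math. {\bf 89} (1967).

\bibitem[St]{St} {\em The Stacks Project},
\texttt{stacks.math.columbia.edu}.

\bibitem[V]{V} P. Valabrega, {\em On the excellent property for power
series rings over polynomial rings}, J. Math. Kyoto Univ. {\bf 15}
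(1975).

\end{thebibliography}

\end{document}
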